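\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\DF}{\Delta^{\mathcal{F}}}
\newcommand{\ve}{\varepsilon}

\title{\huge\bf Eigenfunctions of the Laplace-Beltrami operator at the singular points of a complex space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine the regularity of the eigenfunctions of the Laplace-Beltrami operator on a compact Hermitian complex space of dimension $v>1$ with arbitrary singularities. They extend continuously to the normalization. At each point an eigenfunction is either H\"older continuous or approaches its limit at the exact rate $(\log\frac1r)^{-\mu}$, where $\mu$ is a positive eigenvalue of a finite graph Laplacian built from intersection numbers on a resolution. Every such eigenvalue is realized by a harmonic function, and the smallest one by an eigenfunction. Hence all eigenfunctions are H\"older continuous at a point if and only if the maximal ideal has a single Rees valuation. We also prove a Poincar\'e inequality on all small balls, with a logarithmic loss which is sharp.
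\end{abstract}

\tableofcontents

\section*{Introduction}

The regular part of a projective variety with the Fubini-Study metric is an incomplete manifold whose geometry near the singular set is usually not conical. Nevertheless one half of the classical theory of the Laplacian survives: there is a Sobolev inequality, the spectrum is discrete, the heat operator is trace class and the eigenfunctions are bounded. After the work of Nagase \cite{Nag} and Pati \cite{Pa} in low dimension, this theory was developed by Li and Tian \cite{LT} for projective varieties and by Bei \cite{Bei} for all compact Hermitian complex spaces. The other half of the classical theory consists of the Poincar\'e inequality on balls, the continuity of solutions and their asymptotics at a singular point. This paper supplies it for arbitrary singularities. The answer differs from the classical one, and the difference is governed by the algebraic geometry of the singularity.

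Throughout, $(X,h)$ is a compact and irreducible Hermitian complex space of complex dimension $v>1$, and $\nu:\tilde X\to X$ is its normalization. We regard $\reg(X)$ as a dense open subset of $\tilde X$ and write $\mathcal B(x,\rho)$ for its geodesic balls. The Friedrichs extensions of the Laplace-Beltrami operator and of the Hodge-Kodaira Laplacian on functions are $\DF$ and $\DF_{\overline\partial}$. A complex valued function $u$ on an open subset of $\reg(X)$ is called \emph{admissible} if it is bounded, lies in $W^{1,2}$, and satisfies
\begin{equation}\label{adm}
|\Delta u|\leq K|du|+F
\end{equation}
for some constants $K,F$. We will see that the eigenfunctions of both operators are admissible.

The first section collects the tools we need. The second one begins with two global results.

\begin{teo}\label{poincare}
There is $C>0$ such that, for all $x\in\reg(X)$, all $0<\rho<1/C$ and all $u\in W^{1,2}(\mathcal B(x,C\rho))$,
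\begin{equation}\label{PI}
\inf_{c\in\C}\int_{\mathcal B(x,\rho)}|u-c|^2\dvol_h\leq C\rho^2\log\frac1\rho\int_{\mathcal B(x,C\rho)}|du|^2\dvol_h .
\end{equation}
\end{teo}

\begin{teo}\label{cont}
We have the following properties:
\begin{enumerate}
\item There is $\alpha>0$ such that every admissible function $u$ on $\reg(X)$ satisfies
$$|u(x)-u(y)|\leq C_u\,|\log\dist_h(x,y)|^{-\alpha}\qquad\text{for }\dist_h(x,y)\leq 1/2,$$
and extends continuously to $\tilde X$.
\item The heat kernel of $\DF$ extends continuously to $(0,\infty)\times\tilde X\times\tilde X$, and the eigenfunctions of $\DF$ span a dense subspace of $C(\tilde X)$.
\end{enumerate}
\end{teo}

Our main result gives the exact behaviour at a point $p\in\tilde X$. Embed a neighborhood of $\nu(p)$ in $\C^N$ with $\nu(p)=0$ and put $r=|z|$. Let $\mathfrak m$ be the ideal generated by $z_1,\dots,z_N$ at $p$; when $X$ is normal this is the maximal ideal. By \cite{Hi} there is a resolution $\pi:M\to\tilde X$ of a neighborhood of $p$, biholomorphic over $\reg(X)\setminus\{p\}$, such that
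$$\mathfrak m\,\mathcal O_M=\mathcal O_M(-Z),\qquad Z=\sum_{i\in I}k_iE_i,$$
where $E=\bigcup E_i=\pi^{-1}(p)$ has simple normal crossings. Let $L=\mathcal O_M(-Z)$ and define the non-negative integers
\begin{equation}\label{weights}
m_i=k_i\,(L^{v-1}\cdot E_i),\qquad c_{ij}=k_ik_j\,(L^{v-2}\cdot E_i\cdot E_j)\quad(i\neq j).
\end{equation}
The set $R=\{i:m_i>0\}$ indexes the divisors that appear on the normalized blow-up of $\mathfrak m$, that is, the \emph{Rees valuations} of $\mathfrak m$. We give $\C^R$ the inner product $\langle a,b\rangle=\sum m_ia_i\overline{b_i}$ and define a self-adjoint operator $\cL_p$ on it by
\begin{equation}\label{graph}
\langle\cL_pb,b\rangle=\min\Big\{\sum_{i<j}c_{ij}|\tilde b_i-\tilde b_j|^2\ :\ \tilde b\in\C^I,\ \tilde b|_R=b\Big\}.
\end{equation}
Its matrix has rational entries and does not involve $h$.

\begin{teo}\label{main}
Let $p\in\tilde X$. We have the following properties:
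\begin{enumerate}
\item Let $u$ be admissible near $p$. Then $u$ has a limit $u(p)$, and exactly one of the following holds.
\begin{enumerate}
\item $u$ is H\"older continuous at $p$, that is $|u-u(p)|\leq Cr^{\alpha'}$ for some $\alpha'>0$.
\item There are $\mu>0$, $\delta>0$ and $0\neq b\in\C^R$ with $\cL_pb=\mu b$ such that, for small $\rho$,
$$C^{-1}\Big(\log\frac1\rho\Big)^{-\mu}\leq\sup_{r<\rho}|u-u(p)|\leq C\Big(\log\frac1\rho\Big)^{-\mu},$$
and such that near a general point of $E_i$, for each $i\in R$,
\begin{equation}\label{expansion}
u=u(p)+b_i\Big(\log\frac1r\Big)^{-\mu}+O\Big(\Big(\log\frac1r\Big)^{-\mu-\delta}\Big).
\end{equation}
\end{enumerate}
\item Conversely, let $\cL_pb=\mu b$ with $\mu>0$ and $b\neq0$. Then (b) holds, with this $\mu$ and this $b$, for some admissible harmonic function defined near $p$, and also for some finite linear combination of eigenfunctions of $\DF$.
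\end{enumerate}
\end{teo}

In particular $\cL_p$ does not depend on the resolution. We obtain an algebraic criterion for H\"older continuity.

\begin{cor}\label{rees}
All the eigenfunctions of $\DF$ are H\"older continuous at $p$ if and only if $\mathfrak m$ has exactly one Rees valuation. If there is more than one, let $\mu(p)$ be the smallest positive eigenvalue of $\cL_p$. Then every eigenfunction satisfies $u-u(p)=O((\log\frac1r)^{-\mu(p)})$, at least one has exactly this order, and the factor $\log\frac1\rho$ in \eqref{PI} cannot be replaced by $o(\log\frac1\rho)$.
\end{cor}

Let us compare these statements with earlier work. On cones \cite{Ch} and on algebraic curves \cite{BL} the behaviour of solutions is governed by powers of $r$. H\"older continuity holds on stratified spaces with iterated edge metrics \cite{ACM}. Harnack inequalities are known on area minimizing real hypersurfaces \cite{BG}, and they are studied near certain isolated subanalytic singularities in \cite{Mo}. By Cor. \ref{rees} these conclusions fail on complex spaces in general. For arbitrary complex singularities the best regularity result we know of is the boundedness proved in \cite{Bei}.

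The geometric cause of the logarithm is known. The sheets attached to different Rees valuations are joined only through thin necks, as the separating sets of \cite{BFN} and the thick-thin decomposition of surfaces in \cite{BNP} show. Such necks produce eigenvalues of size $1/|\log t|$ in one-parameter degenerations, see Dai and Yoshikawa \cite{DY} and Cao \cite{Cao}. Graph Laplacians describe the small eigenvalues of pinched hyperbolic surfaces, see \cite{Bu}. We do not use these results. The passage from Th. \ref{poincare} to Th. \ref{cont} is a variant of Widman's hole filling \cite{Wi}. For Th. \ref{main} we test the equation against logarithms of sections of the bundles $\mathcal O(E_i)$. This shows that the averages of $u$ on the sheets approximately solve $s\,a'(s)=-\cL_pa(s)$, where $s=-\log r^2$.

Finally, the third section computes the exponents for some surface singularities. For instance $\mu(p)=2/(l-1)$ at a point of type $A_l$ with $l\geq2$, so H\"older continuity already fails on a normal cubic surface.

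\section{Background material}

We take $\Delta\geq0$ and $d^c=\frac{i}{4\pi}(\overline\partial-\partial)$. Functions are integrated with respect to $\dvol_h$ unless another measure is shown. The constants $C,c>0$, the large exponent $A$ and the small exponent $\delta>0$ may change from line to line.

By definition $X$ is covered by finitely many charts in which it is an analytic subset of a domain in $\C^N$ and $h$ is induced by a smooth ambient Hermitian metric. We may assume $N>v$. In a chart we put $\beta=dd^c|z|^2$. The fundamental form of $h$ has bounded differential. Therefore, for a constant $c_0>0$,
\begin{equation}\label{trace}
\Delta u=-c_0\operatorname{tr}_h(dd^cu)+O(|du|),\qquad 2\Delta_{\overline\partial}u=\Delta u+O(|du|).
\end{equation}

We use the following results of \cite{Bei}. On $\reg(X)$ one has $W^{1,2}=W^{1,2}_0$, and this space embeds continuously in $L^{2v/(v-1)}$. It is the form domain of both $\DF$ and $\DF_{\overline\partial}$. Both operators have discrete spectrum, and $e^{-t\DF}$ is trace class.

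The equality $W^{1,2}=W^{1,2}_0$ allows us to use test functions that do not vanish near $\sing(X)$. The Sobolev inequality makes Moser's iteration for subsolutions available, see \cite{SC}. It also gives the heat kernel bound
\begin{equation}\label{gauss}
H(t,x,y)\leq Ct^{-v}e^{-\dist_h(x,y)^2/(Ct)},\qquad 0<t\leq1,
\end{equation}
see \cite{Gr}.

For analytic sets we refer to \cite{Chi} and for the \L ojasiewicz inequality to \cite{BM}. Locally, an analytic set of pure dimension $k$ has volume $O(\rho^{2k})$ in every ball of radius $\rho$, and the $\ve$-neighborhood of a nowhere dense analytic subset has volume $O(\ve^2)$. On a complex manifold there are thus cut-off functions $\chi_\ve$ which vanish within distance $\ve$ of such a subset, equal $1$ beyond distance $2\ve$, and satisfy
\begin{equation}\label{cut}
\|d\chi_\ve\|_{L^1}\leq C\ve,\qquad\|\chi_\ve\|_{C^j}\leq C_j\ve^{-j}.
\end{equation}
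So such a subset can be ignored when a bounded function is integrated by parts against a smooth form.

For $x\in\tilde X$, take the connected component of $\nu^{-1}\{|z-z(x)|<\rho\}$ which contains $x$, and let $B(x,\rho)$ be its intersection with $\reg(X)$. This set is connected because $\tilde X$ is normal. By \cite{Ku}, a bounded subanalytic set is a finite union of sets in each of which any two points $z,z'$ are joined by a path of length at most $C|z-z'|$. Applied to $\reg(X)$, this shows that $B(x,\rho)$ has diameter at most $C\rho$ for $\dist_h$. Hence, for $x\in\reg(X)$,
\begin{equation}\label{balls}
\mathcal B(x,\rho/C)\subset B(x,\rho)\subset\mathcal B(x,C\rho).
\end{equation}

\begin{prop}\label{local}
The eigenfunctions of $\DF$ and of $\DF_{\overline\partial}$ are admissible. If $x\in\tilde X$, $\rho\leq1/K$ is small and $u$ is admissible on $B(x,2\rho)$, then for every $c\in\C$
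\begin{equation}\label{moser}
\sup_{B(x,\rho)}|u-c|^2+\int_{B(x,\rho)}\frac{|du|^2}{|z-z(x)|^{2v-2}}\leq \frac{C}{\rho^{2v}}\int_{B(x,2\rho)}|u-c|^2+C\rho^4F^2,
\end{equation}
where $C$ depends only on $(X,h)$.
\end{prop}

\begin{proof}
By \eqref{trace} an eigenfunction satisfies $|\Delta u|\leq C(|du|+|u|)$. The function $\phi=(1+|u|^2)^{1/2}$ lies in $W^{1,2}$, and
$$\phi\Delta\phi=\operatorname{Re}(\overline u\Delta u)-(|du|^2-|d\phi|^2).$$
Since $|du|\leq|d\phi|+(|du|^2-|d\phi|^2)^{1/2}$, we get $\Delta\phi\leq C(|d\phi|+\phi)$. Moser's iteration shows that $\phi$ is bounded, so $u$ is admissible.

For \eqref{moser} let now $\phi=|u-c|^2+\rho^4F^2$. Then \eqref{adm} gives
\begin{equation}\label{sub}
\Delta\phi+|du|^2\leq2\rho^{-2}\phi .
\end{equation}
By Moser's iteration the supremum of $\phi$ on $B(x,3\rho/2)$ is bounded by the right hand side of \eqref{moser}.

Next let $\Gamma=(|z-z(x)|_x^2+t)^{1-v}$, where $t>0$ and $|\cdot|_x$ is the ambient metric frozen at $z(x)$. For the frozen metric the trace of $dd^c\Gamma$ on any complex $v$-plane is non-positive. So \eqref{trace} gives $\Delta\Gamma\geq-C|z-z(x)|^{1-2v}$. Let $\chi$ be a smooth radial cut-off between the radii $\rho$ and $3\rho/2$. By the volume bound, the negative part of $\Delta(\chi\Gamma)$ and the function $\rho^{-2}\chi\Gamma$ have integral at most $C$. Testing \eqref{sub} with $\chi\Gamma$ gives $\int\chi\Gamma|du|^2\leq C\sup\phi$. Now let $t\to0$.
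\end{proof}

The next proposition provides projections adapted to a given ball.

\begin{prop}\label{proj}
Let $Y$ be an analytic set of pure dimension $k<N$ near $0\in\C^N$. There are $C>0$ and finitely many unitary coordinate systems $(z',z'')\in\C^k\times\C^{N-k}$, with $z'$ finite on the germ $(Y,0)$, having the following property. For $x\in\C^N$ close to $0$ and $\rho$ small there are one of these systems and $\rho'\in[\rho,C\rho]$ such that
$$Y\cap\{|z'-x'|\leq\rho,\ \rho'\leq|z''-x''|\leq2\rho'\}=\emptyset .$$
\end{prop}

\begin{proof}
Fix a dense sequence of systems for which $z'$ is finite on $(Y,0)$. If the statement fails, there are $x_j\to0$ and $\rho_j\to0$ for which the first $j$ systems fail with $C=j$. By the volume bound and Bishop's theorem, a subsequence of $(Y-x_j)/\rho_j$ converges, locally in the Hausdorff sense, to a set $Y_\infty\subset\C^N$ which is empty or analytic of pure dimension $k$ with Euclidean volume growth. By Stoll's theorem $Y_\infty$ is algebraic. So $|z''|\leq C(1+|z'|)$ on $Y_\infty$ for a non-empty open set of systems. This open set contains a member of our sequence, which then works for all large $j$ in the subsequence. This is a contradiction.
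\end{proof}

We also need a classical observation of Zariski.

\begin{prop}\label{zar}
Let $P'\subset\C^{v-1}$ be a ball and $D$ a disc. Let $\Sigma$ be a closed hypersurface of $P=P'\times D$ contained in $P'\times\frac12D$, and unramified over the complement of a hypersurface $\Sigma'\subset P'$. Then a connected covering of $P\setminus\Sigma$ stays connected over $(\{y\}\times D)\setminus\Sigma$ for every $y\notin\Sigma'$.
\end{prop}

\begin{proof}
Every loop in $P\setminus\Sigma$ can be moved off $\Sigma'\times D$. Over $P'\setminus\Sigma'$ the space $P\setminus\Sigma$ is a fibre bundle with a constant section. This section extends over $P'$, so its loops are contractible in $P\setminus\Sigma$. Hence the fundamental group of the fibre maps onto that of $P\setminus\Sigma$.
\end{proof}

We close this section with the operator $\cL_p$. The coordinates define a holomorphic map $\Phi=[z]:M\to\mathbb{CP}^{N-1}$, and $L=\Phi^*\mathcal O(1)$. Thus $i\in R$ if and only if $\dim\Phi(E_i)=v-1$. The set $R$ is not empty, because $\sum m_i$ is the multiplicity of the branch of $X$ determined by $p$.

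\begin{prop}\label{kernel}
The kernel of $\cL_p$ consists of the constant vectors. If $\cL_pb=\mu b$ and $b$ is extended to $I$ by a minimizer in \eqref{graph}, then
\begin{equation}\label{inter}
\Big(\sum_jb_jk_jE_j+(1+\mu)b_iL\Big)\cdot L^{v-2}\cdot E_i=0\qquad\text{for every }i\in I .
\end{equation}
\end{prop}

\begin{proof}
In general coordinates the branch of $X$ at $p$ is a connected branched covering of arbitrarily small sets $P'\times D$ as in Prop. \ref{zar}. That proposition shows that its restriction to the plane spanned by the last axis and a general line of $\C^{v-1}$ is irreducible. In other words, a general linear subspace $\Lambda\subset\C^N$ of codimension $v-2$ cuts the branch in an irreducible surface germ.

By Bertini's theorem $M'=\Phi^{-1}(\mathbb P\Lambda)$ is a smooth surface, transversal to the strata of $E$, with no component in $E$ or over $\sing(X)$. So $M'$ resolves an irreducible germ, and $M'\cap E$ is connected. The curves $M'\cap E_i$ and $M'\cap E_j$ meet only if $c_{ij}>0$, and $M'\cap E_i\neq\emptyset$ for $i\in R$. Hence any two elements of $R$ are joined by a chain of indices with $c_{ij}>0$. This proves the first assertion.

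The minimizer satisfies $\sum_{j\neq i}c_{ij}(b_i-b_j)=\mu m_ib_i$ for every $i\in I$. From $L=\mathcal O(-Z)$ we get $k_i^2(L^{v-2}\cdot E_i^2)=-m_i-\sum_{j\neq i}c_{ij}$. Therefore
$$k_i\sum_jb_jk_j(E_j\cdot L^{v-2}\cdot E_i)=-m_ib_i-\sum_{j\neq i}c_{ij}(b_i-b_j)=-(1+\mu)m_ib_i,$$
which is \eqref{inter}.
\end{proof}

\section{Main results}

We first prove the two global theorems.

\begin{proof}[Proof of Th. \ref{poincare}]
By compactness and \eqref{balls} it suffices to treat the sets $B(x,\rho)$ with $x$ near the origin of a chart. We may assume that $u$ is real and that the ambient metric is Euclidean. The proof has three steps.

\emph{Choice of a covering.} Prop. \ref{proj} applied to $X$ gives finitely many projections $\Pi:\C^N\to\C^v$. For each one choose a hypersurface germ $\Sigma\subset\C^v$ containing the images of the singular points and of the critical points. Apply Prop. \ref{proj} again to each $\Sigma$. In each of the resulting coordinate systems $\Sigma$ is defined by a reduced Weierstrass polynomial in the last variable, with discriminant $\mathfrak d(y)\not\equiv0$, $y\in\C^{v-1}$.

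Given $(x,\rho)$, choose $\Pi$ adapted to a large fixed multiple of $\rho$, and then coordinates adapted to $\Sigma$ at $(\Pi(x),2\rho)$. We obtain $P=P'\times D$, centred at $\Pi(x)$ and with radii between $2\rho$ and $C\rho$, which satisfies the hypothesis of Prop. \ref{zar}. We also obtain a ball $P''\subset\C^{N-v}$ of comparable radius such that $X\cap(P\times P'')\to P$ is proper. Let $Y$ be the component of $\reg(X)\cap(P\times P'')$ containing $x$. Then $B(x,\rho)\subset Y\subset B(x,C\rho)$, and over $P\setminus\Sigma$ the map $Y\to P$ is a connected covering of bounded degree.

\emph{The inequality for the flat metric.} Since $\vol\{|\mathfrak d|<t\}\leq Ct^c$, we have $|\mathfrak d(y)|\geq\rho^A$ for $y$ in a set $G$ filling at least half of $P'$. For $y\in G$, the part $Y_y$ of $Y$ over $\{y\}\times D$ is connected by Prop. \ref{zar}. It is branched over a bounded number of points of $\frac12D$, whose mutual distances are at least $c\rho^A$.

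Cover $D$ by discs of radius comparable to $\rho^A$ centred at these points, together with a Whitney covering of the rest. This takes $O(\log\frac1\rho)$ convex sets with bounded overlap, and adjacent sets have comparable size and overlap in a definite proportion. Each component of the preimage of one of these sets is a copy of it or a cyclic branched covering of a disc. So it satisfies the scale invariant Poincar\'e inequality. In real dimension two this implies that the means of $u$ on adjacent components differ by at most $C$ times the $L^2$ norm of $du$ on their union. Summing along chains and using the Cauchy-Schwarz inequality we get, for the flat metric,
\begin{equation}\label{slice}
\inf_c\int_{Y_y}|u-c|^2\leq C\rho^2\log\frac1\rho\int_{Y_y}|d(u|_{Y_y})|^2\qquad\text{for almost all }y\in G.
\end{equation}

Let $u_0$ be the mean and $u_1$ the oscillation of $u$ on the fibres of $Y\to P$. Both lie in $W^{1,2}(P\setminus\Sigma)=W^{1,2}(P)$. With $\beta_0=dd^c|\Pi z|^2\leq\beta$, their Dirichlet integrals are at most
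$$C\int_Ydu\wedge d^cu\wedge\beta_0^{v-1}\leq C\int_Y|du|^2 .$$
Inequality \eqref{slice} bounds the $L^2$ norm of $u_1$ on $G\times D$, which fills at least half of $P$. So the Euclidean Poincar\'e inequality on $P$, applied to $u_0$ and to $u_1$, gives a constant $c$ with
\begin{equation}\label{flat}
\int_Y|u-c|^2\beta_0^v\leq C\rho^2\log\frac1\rho\int_Y|du|^2 .
\end{equation}

\emph{Passage from $\beta_0^v$ to $\beta^v$.} Let $\Xi=\beta^j\wedge\beta_0^{v-1-j}$ and $\phi=\chi\cdot(u-c)$ on $Y$, where $\chi$ is pulled back from $C_c^\infty(P)$, with $0\leq\chi\leq1$ and Euclidean gradient $O(1/\rho)$. Since $\phi\in W_0^{1,2}$,
$$\int_Y\phi^2\beta\wedge\Xi=-2\int_Y\phi\,d\phi\wedge d^c|z-x|^2\wedge\Xi .$$
On $Y$ we have $d|z-x|^2\wedge d^c|z-x|^2\leq C\rho^2\beta$ and $d\chi\wedge d^c\chi\leq C\rho^{-2}\beta_0$. Hence the Cauchy-Schwarz inequality gives
$$\int_Y\phi^2\beta\wedge\Xi\leq C\rho^2\int_Yd\phi\wedge d^c\phi\wedge\Xi\leq C\rho^2\int_Y|du|^2+C\int_{Y\cap\supp\chi}|u-c|^2\beta_0\wedge\Xi .$$
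We apply this for $j=v-1,\dots,0$, with nested cut-offs equal to $1$ on $B(x,\rho)$. Together with \eqref{flat} this proves \eqref{PI}.
\end{proof}

\begin{proof}[Proof of Th. \ref{cont}]
Fix $x\in\reg(X)$; no constant below depends on $x$. Put
$$J(\rho)=\rho^{2-2v}\int_{B(x,\rho)}|du|^2,\qquad G(\rho)=\int_0^\rho J(t)\frac{dt}t\leq C\int_{B(x,\rho)}\frac{|du|^2}{|z-x|^{2v-2}} .$$
By \eqref{moser} and Th. \ref{poincare} there is $C'>1$ such that, for small $\rho$,
\begin{equation}\label{hole}
\big(\osc_{B(x,\rho/C')}u\big)^2+G(\rho/C')\leq C\log\frac1\rho\;J(\rho)+CF^2\rho^4 .
\end{equation}
Moreover $G(\rho)-G(\rho/C')\leq CJ(\rho)$. In the variable $\tau=\log\frac1\rho$ we obtain
$$G\leq-C\tau\frac{dG}{d\tau}+CF^2e^{-4\tau},$$
with $C$ independent of $u$. Thus $\tau^{2\alpha}G$ is bounded, where $2\alpha=1/C$.

Given $\rho$, there is therefore $t\in[\rho^{1/2},\rho^{1/4}]$ with $J(t)\leq C_u(\log\frac1\rho)^{-1-2\alpha}$. Inequality \eqref{hole} at the radius $t$ gives $\osc_{B(x,\rho)}u\leq C_u(\log\frac1\rho)^{-\alpha}$. By \eqref{balls} this is the required estimate. For $p\in\tilde X$ the diameter of $B(p,\rho)$ tends to $0$ with $\rho$. So $u$ has a limit at each $p$, and the first point is proved.

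By \eqref{gauss} a normalized eigenfunction with eigenvalue $\lambda$ is bounded by $C(1+\lambda)^{v/2}$. As the heat operator is trace class, the eigenfunction expansion of $H$ converges uniformly for $t\geq t_0>0$. Hence $H$ extends continuously. Likewise, for $f\in L^2$ the expansions of $e^{-t\DF}f$ and of its Laplacian converge uniformly.

Finally let $f\in C(\tilde X)$. It is uniformly continuous for $\dist_h$, since a short path starting near $p$ cannot leave $B(p,\rho)$. Then \eqref{gauss} and $e^{-t\DF}1=1$ show that $e^{-t\DF}f\to f$ uniformly as $t\to0$. This gives the density statement.
\end{proof}

We now prepare the proof of Th. \ref{main}. Fix $p$ and write $\cL=\cL_p$ and $n=v-1$. A linear change of coordinates changes $\log r$ by a bounded function, so we may assume that the ambient metric is Euclidean at $0$. On $M$ put
$$s=-\log r^2,\qquad U_S=\{s>S\},\qquad W_T=\{T\leq s\leq T+1\}.$$
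The numbers $S$ and $T$ are always large, and we use the same letters for the corresponding subsets of $\reg(X)$.

The form $\theta=-dd^cs$ is the pull-back of the Fubini-Study form by $\Phi$. It is smooth and semipositive on $M$ and represents $c_1(L)$. We have
\begin{equation}\label{beta}
\beta=e^{-s}(\theta+ds\wedge d^cs),\qquad e^{ns}\beta^n=\theta^n+n\,ds\wedge d^cs\wedge\theta^{n-1}.
\end{equation}
Let $\sigma_i$ be the canonical section of $\mathcal O(E_i)$ and $s_i=-\log\|\sigma_i\|^2$, with the metrics chosen so that $s=\sum k_is_i$. Off $E$, the form $dd^cs_i$ is the smooth Chern form of $\mathcal O(E_i)$. Fix a smooth metric on $M$, with volume $dV$, and set
$$\lambda=\sum_j\|\sigma_j\|^{-2}dV,\qquad V_i=\{s_j\leq\kappa s\text{ for all }j\neq i\},\qquad\kappa=\Big(4\sum_jk_j\Big)^{-1}.$$
For large $s$ the sets $V_i$ are disjoint. We record four facts, using local coordinates $w$ in which $E$ is a union of coordinate hyperplanes.

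\begin{itemize}
\item[(A)] If $\Xi$ is a smooth $2n$-form then $|ds_i\wedge d^cs_j\wedge\Xi|\leq C\lambda$. Moreover $\lambda(W_T)\leq C$, while $\lambda(W_T\setminus\bigcup V_i)$ and $\int_{W_T}(1+|ds|)\,dV$ are $O(e^{-cT})$.

Indeed, with the other variables fixed, $|w_j|^{-2}$ has bounded integral over $W_T$. Outside $\bigcup V_i$ two of the variables are exponentially small, which gives the second bound. The last one follows from $\int_{W_T}dV=O(e^{-cT})$ and the Cauchy-Schwarz inequality.

\item[(B)] Let $\mathbb S_i\to E_i$ be the normal circle bundle, with fibre angle $\vartheta$. Through a tubular neighborhood, $s$ and the normal direction identify $V_i\cap W_T$ with the complement of a set of measure $O(e^{-cT})$ in the cylinder $[T,T+1]\times\mathbb S_i$. There $\lambda$ is comparable with the product measure. For every smooth $2n$-form $\Xi$ we have, as measures,
\begin{equation}\label{cyl}
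ds\wedge d^cs\wedge\Xi=k_i\,ds\otimes\frac{d\vartheta}{2\pi}\otimes\Xi|_{E_i}+O\big(e^{-cT}\|\Xi\|_{C^1}\big)\lambda .
\end{equation}
Indeed, if $E_i=\{w_1=0\}$ then $s=-k_i\log|w_1|^2+f$, and by the choice of $\kappa$ both $|w_1|$ and $|w_1||df|$ are $O(e^{-cs})$ on $V_i$.

\item[(C)] For $b\in\R^I$ let $\psi_b=\sum b_jk_js_j$ and $\Theta_b=\psi_b/s$. Then $\Theta_b$ is bounded. For every smooth $2n$-form $\Xi$,
$$\int_{V_i\cap W_T}|\psi_b-b_is|\,d\lambda\leq C,\qquad\int_{V_i\cap W_T}|ds\wedge d^c(\psi_b-b_is)\wedge\Xi|\leq Ce^{-cT}.$$
Indeed $\psi_b-b_is$ is a combination of the $s_j$ with $j\neq i$. These are integrable on $E_i$, and $|w_1||ds_j|=O(e^{-cs})$ on $V_i$.

\item[(D)] For the metric $h$ we have $\int_{W_T}e^{ns}|d\Theta_b|^2\leq C/T$.

Indeed, by \eqref{beta}, the form $ds_i\wedge d^cs_i\wedge e^{ns}\beta^n$ is at most $C\lambda+C\sum_{j\neq l}|w_jw_l|^{-2}dV$, the sum being over the variables that define $E$. Integrating first in $w_j$, and using $|w_l|\geq ce^{-T}$, we see that its integral over $W_T$ is $O(T)$. Finally $|d\Theta_b|\leq Cs^{-1}\sum|ds_i|$.
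\end{itemize}

The divisors with $i\notin R$ carry almost no volume, but they transmit the flux between the sheets. The next proposition is what allows us to treat them.

\begin{prop}\label{primitive}
Let $i\in I$ and let $\gamma$ be a smooth closed $2$-form on $M$ with $\int_{E_i}\gamma\wedge\theta^{n-1}=0$. For small $\ve$ there is a smooth $1$-form $\tau$ on $M$, vanishing within distance $\ve^A$ of every $E_j$ with $j\neq i$, such that
$$\|\tau\|_{C^2}\leq\ve^{-A},\qquad\int_{E_i}|(\gamma-d\tau)\wedge\theta^{n-1}|\leq C\ve .$$
\end{prop}

\begin{proof}
It is enough to construct $\tau$ on $E_i$, without the vanishing condition. We can then extend it to $M$ and multiply it by a cut-off \eqref{cut} at scale $\ve^{A+1}$. Let $Y=\Phi(E_i)$. If $\dim Y<n-1$ then $\theta^{n-1}|_{E_i}=0$ and we take $\tau=0$.

Suppose $\dim Y=n$. As $E_i$ is compact and connected, $\gamma\wedge\theta^{n-1}=d\eta$ on $E_i$ with $\eta$ smooth. Off a proper analytic subset $\theta|_{E_i}$ is positive definite, and there $\eta=\tau_0\wedge\theta^{n-1}$ for a unique $1$-form $\tau_0$. By the \L ojasiewicz inequality, $\tau_0$ and its derivatives are bounded by negative powers of the distance to that subset. By \eqref{cut} the form $\tau=\chi_\ve\tau_0$ has the required properties.

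Suppose finally $\dim Y=n-1$. There is a proper analytic subset $Y_0\supset\sing(Y)$ over whose complement $E_i\to Y$ is a submersion. Its fibres are compact curves of constant area. By Stein factorization, and because $E_i$ is irreducible, all the connected components of these fibres are homologous in $E_i$. So the hypothesis says that $\gamma$ has integral zero on each of them.

Let $y\in Y$ have distance at least $\ve$ from $Y_0$. By the \L ojasiewicz inequality and the implicit function theorem, the fibre over $y$ is a graph with bounded slope in each ball of radius $\ve^A$ centred on it. For the same reason, over a ball of radius $\ve^A$ around $y$ the fibration has a trivialization which, together with its inverse, has $C^3$ norm at most $\ve^{-A}$. Each component of the fibre is covered by at most $\ve^{-A}$ graphs of this kind. A chain argument then shows that its first positive eigenvalue is at least $\ve^A$.

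By Hodge theory and elliptic estimates, $\gamma=d\tau_y$ on this fibre with $\|\tau_y\|_{C^2}\leq\ve^{-A}$. Extend $\tau_y$ by means of the trivialization. Then $|\gamma-d\tau_y|\leq\ve$ along all the fibres over a ball around $y$ whose radius is a fixed larger power of $\ve$.

Choose finitely many smooth functions $\chi_y\geq0$ supported in such balls, with $\sum\chi_y\leq1$ and with equality outside the $2\ve$-neighborhood of $Y_0$. Their number and their $C^2$ norms can be bounded by a power of $1/\ve$. Put $\tau=\sum(\chi_y\circ\Phi)\tau_y$. For degree reasons $d(\chi_y\circ\Phi)\wedge\theta^{n-1}=0$ on $E_i$. Since the $2\ve$-neighborhood of $Y_0$ has volume $O(\ve^2)$, integration along the fibres gives the estimate.
\end{proof}

For a bounded function $u$ of class $W^{1,2}$ and $i\in R$, let $a_i(T)$ be the mean of $u$ on $V_i\cap W_T$ with respect to $\lambda$. This defines $a(T)\in\C^R$. We also put
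$$\cE(T)=\int_{W_T}e^{ns}|du|^2\dvol_h .$$

\begin{prop}\label{shell}
There is $\delta>0$ such that the following holds whenever $|u|\leq1$, with $\epsilon(T)=(\cE(T)+1/T)^\delta$.
\begin{enumerate}
\item For $i\in R$ we have $\int_{V_i\cap W_T}|u-a_i(T)|\,d\lambda\leq C\epsilon(T)$.
\item If $i$ and $\gamma$ are as in Prop. \ref{primitive} and $|\chi|\leq1$, then
$$\Big|\int_{V_i\cap W_T}u\,\chi(s)\,ds\wedge d^cs\wedge\gamma\wedge\theta^{n-1}\Big|\leq C\epsilon(T).$$
\end{enumerate}
\end{prop}

\begin{proof}
Both left hand sides are bounded. So it suffices to bound them by $C\ve+C\ve^{-A}\cE(T)^{1/2}$ for all small $\ve\geq1/T$, and then to take $\ve=\epsilon(T)$ with $\delta=1/(2A+2)$.

For the first point, let $\chi_\ve$ be a cut-off \eqref{cut} on $E_i$ which vanishes near the other $E_j$ and near the set where $\theta|_{E_i}$ degenerates. Pull it back to the cylinder of (B). On its support, the \L ojasiewicz inequality shows that $\theta+ds\wedge d^cs$ is at least $\ve^A$ times the product metric. Hence on the cylinder
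$$\|d(\chi_\ve u)\|_{L^1}\leq C\ve+C\ve^{-A}\cE(T)^{1/2}.$$
The cylinder is compact and connected, so the $L^1$ Poincar\'e inequality gives the claim.

For the second point we may assume that $\chi\in C_c^\infty(T,T+1)$. Take $\tau$ from Prop. \ref{primitive}. Since $\ve\geq1/T$, the set $\supp\tau\cap W_T$ lies in $V_i$. By \eqref{cyl}, replacing $\gamma$ by $d\tau$ changes the integral by $O(\ve)$. After this replacement Stokes' theorem bounds the integral by
$$\Big|\int\chi\,du\wedge\tau\wedge ds\wedge d^cs\wedge\theta^{n-1}\Big|+\Big|\int\chi\,u\,\tau\wedge ds\wedge\theta^n\Big| .$$
The second term is $O(\ve^{-A}e^{-cT})$ by (A). The form $ds\wedge d^cs\wedge\theta^{n-1}$ is positive and at most $e^{ns}\beta^n$. So by the Cauchy-Schwarz inequality the first term is at most $C\cE(T)^{1/2}\|\tau\|_{C^0}\lambda(W_T)^{1/2}$.
\end{proof}

The following identity is the point where the operator $\cL$ appears.

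\begin{prop}\label{identity}
Let $b$ be a real eigenvector of $\cL$ with eigenvalue $\mu\geq0$, extended to $I$ as in Prop. \ref{kernel}. Fix a smooth non-decreasing function $\chi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $S+2\leq T\leq T'\leq9S$ put
$$\xi(s)=(s/S)^\mu\big(\chi(s-T)-\chi(s-T')\big),\qquad\phi=e^{ns}\xi(s)\,\Theta_b .$$
Suppose that $|u|\leq1$ and $\int_{U_{S+2}}e^{ns}|du|^2\leq C$. Then, for a constant $c_v>0$ depending only on $v$,
$$c_v\int h(du,d\phi)=\Big(\frac{T'}S\Big)^\mu\langle a(T'),b\rangle-\Big(\frac TS\Big)^\mu\langle a(T),b\rangle+O\big(\epsilon(T)+\epsilon(T')+S^{-\delta}\big).$$
\end{prop}

\begin{proof}
The metric $h$ agrees with the Euclidean one up to a relative error $O(e^{-s/2})$. By (D), replacing $h$ by the Euclidean metric changes the left hand side by $O(e^{-cS})$. For the right choice of $c_v$ it then becomes
$$\frac1n\int du\wedge d^c\phi\wedge\beta^n=-\frac1n\int u\,dd^c\phi\wedge\beta^n .$$
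Write $\psi=\psi_b$, $\gamma=dd^c\psi$ and $\zeta=\xi/s$, so that $\phi=e^{ns}\zeta\psi$. From \eqref{beta} we compute
\begin{align*}
dd^c\phi\wedge\beta^n={}&(\zeta''+n\zeta')\,\psi\,ds\wedge d^cs\wedge\theta^n+2(\zeta'+n\zeta)\,ds\wedge d^c\psi\wedge\theta^n\\
&+n\zeta\,ds\wedge d^cs\wedge\gamma\wedge\theta^{n-1}+\big(\zeta\gamma-(\zeta'+n\zeta)\psi\,\theta\big)\wedge\theta^n .
\end{align*}
By (A), the last term and the complement of $\bigcup V_i$ contribute $O(e^{-cS})$. On $V_i$ we replace $\psi$ by $b_is$ in the first two terms. By (C) the error is $O(1/S)$, because $\zeta'$ and $\zeta''$ are $O(1/S)$ on $W_T\cup W_{T'}$ and $O(1/S^2)$ elsewhere. Setting $\gamma_i=\gamma+(1+\mu)b_i\theta$, what remains on $V_i$ is
\begin{equation}\label{reduced}
b_i\Big(\xi''+n\xi'-\frac{n\mu}s\xi\Big)\,ds\wedge d^cs\wedge\theta^n+\frac{n\xi}s\,ds\wedge d^cs\wedge\gamma_i\wedge\theta^{n-1}.
\end{equation}

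Equation \eqref{inter} says exactly that $\int_{E_i}\gamma_i\wedge\theta^{n-1}=0$. By the second point of Prop. \ref{shell}, the second term of \eqref{reduced} contributes at most
$$\frac CS\sum_{0\leq j\leq9S}\epsilon(T+j).$$
This is $O(S^{-\delta})$ by concavity, since $\sum_j\cE(T+j)\leq C$.

In the first term of \eqref{reduced}, the bracket is the sum of three functions. One is $O(S^{-2})$, and it contributes $O(1/S)$. The other two contain the derivatives of $\chi$. They are bounded and supported in $[T,T+1]$ and in $[T',T'+1]$, and their integrals are
$$n(T/S)^\mu+O(1/S)\qquad\text{and}\qquad-n(T'/S)^\mu+O(1/S).$$
If $i\notin R$ then $\theta^n|_{E_i}=0$, and by \eqref{cyl} their contribution is exponentially small. If $i\in R$, the first point of Prop. \ref{shell} lets us replace $u$ by $a_i(T)$ on $W_T$ and by $a_i(T')$ on $W_{T'}$. Now \eqref{cyl} and $k_i\int_{E_i}\theta^n=m_i$ give the statement.
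\end{proof}

For an admissible $u$, let $a^\perp(T)$ be the component of $a(T)$ orthogonal to the constants, and let
$$\Omega(S)=\osc_{U_S}u+Fe^{-S/2}.$$
Clearly $\|a^\perp(T)\|\leq C\osc_{U_T}u$.

\begin{prop}\label{key}
There are $C_1,\ell_0,\delta>0$, depending only on $X,h,p$ and $K$, with the following property. If $u$ is admissible on $U_S$, $\ell_0\leq\ell\leq S$ and $S+\ell\leq T\leq T'\leq4S$, then
\begin{align}
\|a(T')-(T'/T)^{-\cL}a(T)\|&\leq C_1\ell^{-\delta}\Omega(S),\label{k1}\\
\int_{V_i\cap W_T}|u-a_i(T)|\,d\lambda&\leq C_1\ell^{-\delta}\Omega(S)\qquad(i\in R),\label{k2}\\
\Omega(T)&\leq C_1\|a^\perp(T)\|+C_1\ell^{-\delta}\Omega(S).\label{k3}
\end{align}
\end{prop}

\begin{proof}
After subtracting a constant and rescaling we may assume that $\Omega(S)=1$ and $|u|\leq1$. By \eqref{moser} the hypothesis of Prop. \ref{identity} holds. By \eqref{adm} we have $\int h(du,d\phi)=\int\phi\,\Delta u=O(e^{-cS})$. Letting $b$ run through an orthonormal basis of eigenvectors, we get
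\begin{equation}\label{prelim}
\|a(T')-(T'/T)^{-\cL}a(T)\|\leq C\big(\epsilon(T)+\epsilon(T')+S^{-\delta}\big),\qquad S+2\leq T\leq T'\leq9S .
\end{equation}

We claim that $\cE(T)\leq C\ell^{-\delta}$ for every $T\in[S+\ell/2,8S]$. Since the total energy is bounded, there are $T_1\in[T-\sqrt\ell,T-1]$ and $T_2\in[T+1,T+\sqrt\ell]$ with $\cE(T_1)+\cE(T_2)\leq C\ell^{-1/2}$. As $T_2/T_1=1+O(\ell^{-1/2})$, inequality \eqref{prelim} gives $\|a(T_1)-a(T_2)\|\leq C\ell^{-\delta}$.

Now apply Prop. \ref{identity} to $|u|^2$, between $T_1$ and $T_2$, with $b=(1,\dots,1)$ and $\mu=0$. Here $\phi\geq0$, and $\phi=e^{ns}$ on $W_T$. We have $\Delta|u|^2=2\operatorname{Re}(\overline u\Delta u)-2|du|^2$. By Prop. \ref{shell} the means of $|u|^2$ at the level $T_j$ are $|a_i(T_j)|^2+O(\ell^{-\delta})$. Hence
$$2c_v\cE(T)\leq\|a(T_1)\|^2-\|a(T_2)\|^2+C\ell^{-\delta}\leq C\ell^{-\delta},$$
which is the claim. Together with \eqref{prelim} and Prop. \ref{shell}, it proves \eqref{k1} and \eqref{k2} on the larger range $[S+\ell/2,8S]$.

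For \eqref{k3}, let $c$ be the constant part of $a(T)$. By \eqref{k1},
$$|a_i(T'')-c|\leq C\|a^\perp(T)\|+C\ell^{-\delta}\qquad\text{for }T-2\leq T''\leq8S .$$
The measure $e^{vs}\dvol_h$ is comparable with $\theta^v+v\,ds\wedge d^cs\wedge\theta^n$. So it is at most $C\lambda$, and by (A) and \eqref{cyl} it is exponentially small outside $\bigcup_{i\in R}V_i$. We sum \eqref{k2} over the shells $W_{T-2+j}$ with the weights $e^{-vj}$, and use $|u|\leq1$ beyond the level $8S$. This gives
$$e^{vT}\int_{U_{T-2}}|u-c|^2\leq C\|a^\perp(T)\|^2+C\ell^{-\delta}.$$
Now \eqref{moser} gives \eqref{k3}, with a smaller $\delta$, because $Fe^{-T/2}\leq e^{-\ell/2}$.
\end{proof}

\begin{proof}[Proof of Th. \ref{main}]
For $b\in\R^R$ we now define $\Theta_b$ by extending $b$ by zero. Enlarge $C_1$ so that $\osc\Theta_b\leq C_1\|b\|$. Let $\mu_*$ be the largest eigenvalue of $\cL$ and put $c_1=2^{-\mu_*}/(8C_1)$. Fix $\ell\geq\ell_0$ with $C_1\ell^{-\delta}\leq\min(1/4,c_1)$. We call a level $S$ \emph{slow} for $u$ if
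$$\|a^\perp(2S)\|\geq c_1\Omega(S)>0 .$$
Below we consider only levels $S\geq S_1$, where $S_1$ is large and depends only on $X,h,p$ and $K$.

\emph{No slow level.} Suppose that $\Omega(S+\ell)>\Omega(S)/2$. Then \eqref{k3} gives $\|a^\perp(S+\ell)\|\geq\Omega(S)/(4C_1)$. By \eqref{k1} we get $\|a^\perp(2S)\|\geq2c_1\Omega(S)-c_1\Omega(S)$, so $S$ is slow. Hence, if no level is slow, then $\Omega(S+\ell)\leq\Omega(S)/2$ for all large $S$. So $\Omega$ decays exponentially in $S$, and this is alternative (a).

\emph{A slow level.} Suppose that $S$ is slow, and apply Prop. \ref{key} with $S$ in place of $\ell$. For $S_1$ large we obtain
$$\Omega(2S)\leq2C_1\|a^\perp(2S)\|,\qquad\|a^\perp(4S)-2^{-\cL}a^\perp(2S)\|\leq CS^{-\delta}\|a^\perp(2S)\| .$$
So $\|a^\perp(4S)\|\geq2^{-\mu_*-1}\|a^\perp(2S)\|\geq c_1\Omega(2S)>0$, and $2S$ is slow as well. By induction the bounded sequence $x_j=a^\perp(2^jS)$, $j\geq1$, satisfies
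$$\|x_{j+1}-2^{-\cL}x_j\|\leq C2^{-\delta j}\|x_j\|,\qquad\|x_{j+1}\|\geq c\|x_j\|>0,\qquad\Omega(2^jS)\leq C\|x_j\| .$$

Let $\mu$ be the supremum of the $t$ with $x_j=O(2^{-tj})$; it is finite. Then $x_{j+1}-2^{-\cL}x_j=O(2^{-(\mu+\delta/2)j})$. We solve this recursion in each eigenspace of $\cL$. For a smaller $\delta$, the component of $x_j$ with eigenvalue $\mu'$ is
$$O(2^{-(\mu+\delta)j})\quad\text{if }\mu'>\mu,\qquad 2^{-\mu'j}b'+O(2^{-(\mu+\delta)j})\quad\text{if }\mu'\leq\mu .$$
The definition of $\mu$ forces $b'=0$ when $\mu'<\mu$. It also forces $\mu$ to be an eigenvalue whose $b'$ is not zero. As $b'$ is orthogonal to the constants, Prop. \ref{kernel} gives $\mu>0$.

Thus $\Omega(T)=O(T^{-\mu})$, and $u$ has a limit at $p$. By \eqref{k1} the constant part of $a$ varies by $O(T^{-\mu-\delta})$ between $T$ and $2T$. Using \eqref{k1} also for the intermediate levels we find
$$a_i(T)=u(p)+b_i\,(T/2)^{-\mu}+O(T^{-\mu-\delta}),\qquad\cL b=\mu b,\quad b\neq0 .$$
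This gives the two-sided bound in (b).

Consider a point of $E_i$, $i\in R$, at which $\theta|_{E_i}$ is positive definite, and which lies neither on another $E_j$ nor in the closure of $(\nu\circ\pi)^{-1}(\sing(X))\setminus E$. Near it the metrics $e^Th$ have uniformly bounded geometry on the cylinders of (B). So interior elliptic estimates turn \eqref{k2} into the pointwise bound $u-a_i(T)=O(T^{-\mu-\delta})$. This is \eqref{expansion}, and the first point is proved.

\emph{Existence.} It suffices to treat real eigenvectors. For real $b$ orthogonal to the constants, let $u_b$ minimize the Dirichlet integral on $U_{S-2}$ among the functions in $\Theta_b+W^{1,2}_0(U_{S-2})$. It is harmonic and linear in $b$. By truncation, $\Omega(S)\leq\osc\Theta_b\leq C_1\|b\|$. The Sobolev inequality and (D) give
$$e^{vS}\int_{U_{S-2}}|u_b-\Theta_b|^2\leq Ce^{nS}\int_{U_{S-2}}|d\Theta_b|^2\leq C\|b\|^2/S .$$
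On $V_i\cap W_T$ with $i\in R$ we have $\lambda\leq C_\ve e^{vs}\dvol_h$ outside a set of $\lambda$-measure $\ve$. Since $u_b-\Theta_b$ is bounded, it follows from (C) that $a(S+\ell)\to b$ as $S\to\infty$. By \eqref{k1}, for a fixed large $S$ and all $b$,
\begin{equation}\label{margin}
\|a^\perp(2S)\|\geq6c_1C_1\|b\|,\qquad\Omega(S)\leq C_1\|b\| .
\end{equation}
So $S$ is slow for $u_b$ whenever $b\neq0$.

We have found a space of dimension $|R|-1$ all of whose non-zero elements satisfy (b). Filter it by the order of decay of $u-u(p)$. The leading coefficient embeds the graded piece of order $\mu$ in $\ker(\cL-\mu)$. The eigenspaces with $\mu>0$ have total dimension $|R|-1$, so all these embeddings are onto. This proves the assertion for harmonic functions.

Finally let $\chi$ be a smooth function of $r^2$ which equals $1$ on $U_{S-1}$ and is supported in $U_{S-2}$. Then $\chi u_b$ is in the domain of $\DF$, and $\Delta(\chi u_b)$ is supported at positive distance from $U_S$. Put $f_t=e^{-t\DF}(\chi u_b)$. By \eqref{gauss}, $\Delta f_t\to0$ uniformly on $U_S$ as $t\to0$. Integrating in $t$, also $f_t\to u_b$ uniformly on $U_S$.

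The eigenfunction expansions of $f_t$ and $\Delta f_t$ converge uniformly. Truncating them we get finite combinations $\tilde u_b$ of eigenfunctions, linear in $b$, such that $|\tilde u_b-u_b|+|\Delta\tilde u_b|$ is bounded on $U_S$ by an arbitrarily small multiple of $\|b\|$. By the margin in \eqref{margin}, $S$ is slow for every $\tilde u_b$ with $b\neq0$. The same dimension count concludes the proof.
\end{proof}

\begin{proof}[Proof of Cor. \ref{rees}]
By Prop. \ref{kernel}, $\cL_p$ has a positive eigenvalue if and only if $|R|>1$. If $|R|=1$, alternative (b) cannot occur. If $|R|>1$, the first point of Th. \ref{main} gives the upper bound. By the second point some finite combination of eigenfunctions has exactly the order $\mu(p)$, and hence so has one of its summands.

For the last assertion take a non-constant $b$. By \eqref{cyl}, (C) and (D),
$$\inf_{c'\in\C}\int_{B(p,\rho)}|\Theta_b-c'|^2\geq c\rho^{2v},\qquad\int_{B(p,C\rho)}|d\Theta_b|^2\leq\frac{C'\rho^{2v-2}}{\log(1/\rho)} .$$
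In view of \eqref{balls}, the logarithm in \eqref{PI} is needed.
\end{proof}

We do not claim that the exponent $\alpha$ of Th. \ref{cont}, or the H\"older exponent in alternative (a), is optimal. By Cor. \ref{rees} we must have $\alpha\leq\mu(p)$ at every point with more than one Rees valuation.

\section{The Laplace-Beltrami operator on singular complex surfaces}

When $v=2$ the weights \eqref{weights} are $m_i=-k_i\,(Z\cdot E_i)$ and $c_{ij}=k_ik_j\,(E_i\cdot E_j)$. So \eqref{graph} is the energy of the dual graph of $E$, seen as an electrical network with terminals in $R$. A chain of $q$ edges of conductance $1$ through vertices outside $R$ acts as one edge of conductance $1/q$.

\begin{teo}\label{surfaces}
Let $v=2$ and let $p$ be a normal point of $X$. We have the following properties:
\begin{enumerate}
\item If $p$ is of type $A_1$, $D_l$, $E_6$, $E_7$ or $E_8$, then every admissible function is H\"older continuous at $p$.
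\item If $p$ is of type $A_l$ with $l\geq2$, then the only positive eigenvalue of $\cL_p$ is $2/(l-1)$.
\item If $p$ is the cusp $z_1z_2z_3+z_1^{l_1}+z_2^{l_2}+z_3^{l_3}=0$ with all $l_j\geq4$, and $t_j=1/(l_j-3)$, then the positive eigenvalues of $\cL_p$ are
$$t_1+t_2+t_3\pm\sqrt{t_1^2+t_2^2+t_3^2-t_1t_2-t_1t_3-t_2t_3}.$$
\end{enumerate}
\end{teo}

\begin{proof}
For a rational double point we use the minimal resolution, on which $Z$ is the fundamental cycle. Then $Z\cdot E_i<0$ exactly for the vertices adjacent to the extra vertex of the extended Dynkin diagram. In the cases of the first point there is one such vertex, so $|R|=1$.

For $A_l$ the graph is a chain with $l-1$ edges and all $k_i=1$. The set $R$ consists of its two ends, each with $m_i=1$. Thus $\langle\cL_pb,b\rangle=|b_1-b_l|^2/(l-1)$, which gives the second point.

For the cusp, the blow-up of the origin has a reduced triangle of lines as exceptional divisor. Near its $j$-th vertex the surface is isomorphic to $xy=w^{l_j-3}$, and $\mathfrak m$ is generated by $w$. Resolving these points joins the three lines by chains with $l_j-3$ edges, and all $k_i=1$. The set $R$ consists of the three lines, each with $m_i=1$. So $\cL_p$ is the Laplacian of a triangle with conductances $t_1,t_2,t_3$, and its eigenvalues are those stated.
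\end{proof}

The exponents need not be rational: for $(l_1,l_2,l_3)=(4,5,6)$ they are $(11\pm\sqrt{13})/6$. We end with a family of projective examples.

\begin{cor}
Let $l\geq2$ and give $X_l=\{x_0^{l-1}x_1x_2=x_3^{l+1}\}\subset\mathbb{CP}^3$ the Fubini-Study metric. Then $\DF$ has an eigenfunction whose oscillation on the ball of radius $\rho$ around $[1:0:0:0]$ is comparable with $(\log\frac1\rho)^{-2/(l-1)}$. In particular the normal cubic surface $X_2$ has an eigenfunction which is not H\"older continuous, and the exponent in Th. \ref{cont} cannot be bounded below in terms of the dimension alone.
\end{cor}

\begin{proof}
The point $[1:0:0:0]$ is of type $A_l$. Apply Th. \ref{surfaces} and Cor. \ref{rees}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACM} K. Akutagawa, G. Carron, R. Mazzeo, H\"older regularity of solutions for Schr\"odinger operators on stratified spaces, \emph{J. Funct. Anal.} 269 (2015).

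\bibitem{Bei} F. Bei, On the Laplace-Beltrami operator on compact complex spaces, \emph{Trans. Amer. Math. Soc.} 372 (2019).

\bibitem{BM} E. Bierstone, P. Milman, Semianalytic and subanalytic sets, \emph{Publ. Math. IH\'ES} 67 (1988).

\bibitem{BFN} L. Birbrair, A. Fernandes, W. Neumann, Separating sets, metric tangent cone and applications for complex algebraic germs, \emph{Selecta Math.} 16 (2010).

\bibitem{BNP} L. Birbrair, W. Neumann, A. Pichon, The thick-thin decomposition and the bilipschitz classification of normal surface singularities, \emph{Acta Math.} 212 (2014).

\bibitem{BG} E. Bombieri, E. Giusti, Harnack's inequality for elliptic differential equations on minimal surfaces, \emph{Invent. Math.} 15 (1972).

\bibitem{BL} J. Br\"uning, M. Lesch, On the spectral geometry of algebraic curves, \emph{J. Reine Angew. Math.} 474 (1996).

\bibitem{Bu} M. Burger, Small eigenvalues of Riemann surfaces and graphs, \emph{Math. Z.} 205 (1990).

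\bibitem{Cao} J. Cao, Asymptotics of small eigenvalues on degenerations of K\"ahler manifolds, arXiv:2605.08023.

\bibitem{Ch} J. Cheeger, Spectral geometry of singular Riemannian spaces, \emph{J. Differential Geom.} 18 (1983).

\bibitem{Chi} E. M. Chirka, \emph{Complex analytic sets}, Kluwer, 1989.

\bibitem{DY} X. Dai, K.-I. Yoshikawa, Degeneration of Riemann surfaces and small eigenvalues of the Laplacian, arXiv:2509.06151.

\bibitem{Gr} A. Grigor'yan, \emph{Heat kernel and analysis on manifolds}, AMS and International Press, 2009.

\bibitem{Hi} H. Hironaka, Resolution of singularities of an algebraic variety over a field of characteristic zero I, II, \emph{Ann. of Math.} 79 (1964).

\bibitem{Ku} K. Kurdyka, On a subanalytic stratification satisfying a Whitney property with exponent 1, in \emph{Real algebraic geometry}, Lecture Notes in Math. 1524, Springer, 1992.

\bibitem{LT} P. Li, G. Tian, On the heat kernel of the Bergmann metric on algebraic varieties, \emph{J. Amer. Math. Soc.} 8 (1995).

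\bibitem{Mo} F. Mosca, Harmonic functions near isolated subanalytic singularities: generalized horns and regular blow-up, arXiv:2611.31091.

\bibitem{Nag} M. Nagase, On the heat operators of normal singular algebraic surfaces, \emph{J. Differential Geom.} 28 (1988).

\bibitem{Pa} V. Pati, The heat trace on singular algebraic threefolds, \emph{J. Differential Geom.} 37 (1993).

\bibitem{SC} L. Saloff-Coste, \emph{Aspects of Sobolev-type inequalities}, Cambridge University Press, 2002.

\bibitem{Wi} K.-O. Widman, H\"older continuity of solutions of elliptic systems, \emph{Manuscripta Math.} 5 (1971).

\end{thebibliography}

\end{document}
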